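\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\T}{\mathsf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\PSPACE}{\textup{\textsf{PSPACE}}}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\sharpP}{\textup{\textsf{\#P}}}
\newcommand{\GapP}{\textup{\textsf{GapP}}}
\newcommand{\CeqP}{\textup{\textsf{C$_=$P}}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

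\title[Homomorphisms between Specht modules are $\PSPACE$-hard]{Homomorphisms between Specht modules and between generalized Verma modules are as hard as polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is $\PSPACE$-complete to decide, given a prime $p$ and two partitions, whether there is a nonzero homomorphism between the corresponding Specht modules in characteristic~$p$. The same holds for generalized Verma modules of $\gl_N(\CC)$, even when the target is induced from a character. Hence the dimensions of these homomorphism spaces have no combinatorial interpretation unless $\NP=\PSPACE$, and no signed one unless the counting hierarchy collapses.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Two classical results describe homomorphism spaces completely. For the Specht modules of the symmetric group $\Sy_r$ over $\CC$,
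\begin{equation}\label{eq:schur}
\dim\Hom(S^\mu,S^\la)=\delta_{\la\mu}.
\end{equation}
For the Verma modules of $\gl_N(\CC)$ with integral highest weights, Verma \cite{Ver} and Bernstein--Gelfand--Gelfand \cite{BGG} showed that
\begin{equation}\label{eq:bgg}
\dim\Hom\big(M(\la),M(\mu)\big)=\begin{cases}1&\text{if $\la$ is strongly linked to $\mu$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
The condition in \eqref{eq:bgg} is a comparison in the Bruhat order, which takes polynomial time.

Each formula has a natural extension that has been open since the 1970s. In \eqref{eq:schur}, replace $\CC$ by a field of characteristic $p$, as in the work of Carter and Lusztig \cite{CL}. In \eqref{eq:bgg}, replace the Borel subalgebra by a parabolic subalgebra $P$, and so pass to the \emph{generalized Verma modules} $M_P(\la)$ studied by Lepowsky \cite{Lep}. In both cases the problem is to say when a nonzero homomorphism exists, and how many there are. We show that neither problem has an answer resembling \eqref{eq:schur} or \eqref{eq:bgg}, under standard assumptions in complexity theory. All inputs in this paper are written in unary.

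\begin{theorem}\label{thm:main}
Let $f$ be either of the functions
\[
(p,\la,\mu)\mapsto\dim\Hom_{\mathbb F_p\Sy_r}(S^\mu,S^\la),\qquad
(P,\la,\mu)\mapsto\dim\Hom_{\gl_N(\CC)}\big(M_P(\la),M_P(\mu)\big).
\]
If $f\in\sharpP$, then $\NP=\PSPACE$, so the polynomial hierarchy collapses to its first level. If $f\in\GapP$, then $\CeqP=\PSPACE$, so the counting hierarchy collapses.
\end{theorem}

We obtain this by determining the complexity of the two existence problems.

\begin{theorem}\label{thm:specht}
The language $\{(p,\la,\mu)\mid\Hom_{\mathbb F_p\Sy_r}(S^\mu,S^\la)\ne0\}$ is $\PSPACE$-complete under many-one reductions.
\end{theorem}

\begin{theorem}\label{thm:verma}
The language $\{(P,\la,\mu)\mid\Hom_{\gl_N(\CC)}(M_P(\la),M_P(\mu))\ne0\}$, with $\la,\mu$ integral, is $\PSPACE$-complete under many-one reductions. This remains true when $M_P(\mu)$ is required to be \emph{scalar}, that is, induced from a one-dimensional module.
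\end{theorem}

The prime in Theorem~\ref{thm:specht} is part of the input. We do not prove hardness for a fixed prime, see \S\ref{ss:fixed}.

\subsection{Combinatorial interpretations and vanishing}
A function lies in $\sharpP$ if it counts objects of polynomial size that can be recognized in polynomial time. Tableau rules such as the Littlewood--Richardson rule are of this kind. The class $\GapP$ consists of differences of two such functions, and so contains signed rules such as the Murnaghan--Nakayama rule.

Our strategy comes from Ikenmeyer, Pak and Panova \cite{IPP}. A counting rule supplies a short certificate for every nonzero value, so one can refute all such rules at once by showing that vanishing is hard. They did this for the squares of the characters of $\Sy_r$. To control the terms in a character formula, they placed the rows of a partition at multiples of a large integer. We use a similar spacing to control the filtrations of tensor products.

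Their method of encoding does not carry over, since it starts from a signed formula and here none is available. We instead make a homomorphism space equal to the solution space of a linear system. The unknowns are indexed by the independent sets of a graph, and the equations describe tokens sliding along its edges.

\subsection{Related work}
For Specht modules, James \cite[Thm.~24.4]{Jam} determined the maps from the trivial module. Carter and Payne \cite{CP} constructed maps that move boxes from one row to another, and this family was enlarged in \cite{FM,LM}. Row and column removal theorems appear in \cite{FL}. Dodge \cite{Dod} and Lyle \cite{Lyl} proved that the dimensions are unbounded in odd characteristic.

For generalized Verma modules, Boe \cite{Boe} studied when the map induced from Verma modules vanishes. The Hermitian symmetric case was treated in \cite{BES}, and spaces of dimension greater than one were found in \cite{IS}. Matumoto \cite{Mat} classified the homomorphisms for $\gl_N$ when \emph{both} modules are scalar. By Theorem~\ref{thm:verma}, one scalar module is not enough for such a classification. We know of no earlier hardness result for either problem.

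Our tools are the Arakawa--Suzuki functor \cite{AS}, the categorical actions of Chuang--Rouquier \cite{CR} and Riche--Williamson \cite{RW}, and Rouquier's complexes \cite{Rou}. The histories of \S\ref{ss:program} are a variant of Deodhar's distinguished subexpressions \cite{Deo}. Williamson \cite{Wil} showed how to carry out a prescribed computation inside the Hecke category, in order to produce torsion. Sliding tokens as a source of $\PSPACE$-hardness are due to Hearn and Demaine \cite{HD}.

\section{Preliminaries}

\subsection{Notation}
We use two settings. In \emph{characteristic $p$}, the field $\kk$ is algebraically closed, modules are rational $\GL_N$-modules, and $\Delta(\mu)$, $\nabla(\mu)$ are the Weyl and dual Weyl modules \cite{Jan}. In \emph{characteristic $0$}, we have $\kk=\CC$, modules lie in the parabolic category $\mathcal O$ of a block upper triangular subalgebra $P\subseteq\gl_N$, and $\Delta(\mu)=M_P(\mu)$ has dual $\nabla(\mu)$ \cite[Ch.~9]{Hum}.

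The \emph{beads} of a weight $\mu\in\ZZ^N$ are the integers $\beta_r=\mu_r-r+1$. A weight is dominant if its beads strictly decrease. In characteristic $0$ this is required only within each block of $P$, and $M_P(\mu)$ is scalar if the beads in each block are consecutive. By the linkage principle, the highest weights of all composition factors of $\Delta(\mu)$ have the same multiset of beads, taken modulo $p$ in characteristic $p$.

Write $\Sing_\la M$ for the space of highest weight vectors of weight $\la$ in $M$, so that $\Sing_\la M=\Hom(\Delta(\la),M)$ for dominant $\la$. This functor is exact on modules with a $\nabla$-filtration, and it counts the sections $\nabla(\la)$. For $p>2$ and partitions $\la,\mu$ of $r$ with at most $N$ parts, we have \cite[Thm.~3.7]{CL}
\begin{equation}\label{eq:CL}
\Hom_{\GL_N}\big(\Delta(\la),\Delta(\mu)\big)\cong\Hom_{\kk\Sy_r}(S^\mu,S^\la).
\end{equation}

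\subsection{Adding boxes}\label{ss:boxes}
Let $V$ be the natural module, and let $E_{ab}$ be the matrix units. Number the copies of $V$ in $V^{\otimes d}\otimes Y$ by $1,\dots,d$, starting next to $Y$. Let $(k\,l)$ exchange two copies, and put
\[
s_k=(k\ \,k{+}1),\qquad \Omega_k=\sum_{a,b}E_{ab}^{(k)}E_{ba}^{Y},\qquad x_k=\Omega_k+\sum_{l<k}(l\,k).
\]
The $x_k$ are commuting module endomorphisms, and $x_{k+1}=s_kx_ks_k+s_k$.

In characteristic $p$, let $F_iY$ be the generalized $i$-eigenspace of $x_1$ on $V\otimes Y$, and let $E_i$ be the functor biadjoint to $F_i$. The following facts are in \cite[\S7.5]{CR} and \cite[Part~2]{RW}.
\begin{itemize}
\item $F_i$ is exact. The module $F_i\nabla(\mu)$ has a $\nabla$-filtration with one section for each way of moving a bead of residue $i$ up by one to a free place.
\item $E_iF_l\cong F_lE_i$ for $i\ne l$.
\item On a linkage class with one bead of residue $i$ and none of residue $i+1$, the functor $F_i$ is an equivalence with inverse $E_i$.
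\end{itemize}
The generalized eigenspace of $(x_1,\dots,x_d)$ for $(i_1,\dots,i_d)$ is $F_{i_d}\cdots F_{i_1}Y$. If $i_k\ne i_{k+1}$, then
\[
\theta_k=s_k-(x_{k+1}-x_k)^{-1}
\]
maps it to the eigenspace with $i_k$ and $i_{k+1}$ exchanged. The map $\theta_k$ interchanges the actions of $x_k$ and $x_{k+1}$, and commutes with the other $x_l$.

\subsection{Wall crossing}\label{ss:walls}
Let $p>n\ge3$. A \emph{word} is a vector $g\in\ZZ^n$, and its entries are called \emph{labels}. Let $\Delta(g)$ and $\nabla(g)$ be the $\GL_n$-modules whose set of beads is $\{png_j+j\mid 1\le j\le n\}$. Up to a power of the determinant, they lie in the principal block.

For $1\le j<n$, let $\Theta_j=E_jF_j$ be the wall-crossing functor. It has adjunction maps $\iota_j:\id\to\Theta_j$ and $\varepsilon_j:\Theta_j\to\id$. Define
\[
\T_j=[\,\Theta_j\xrightarrow{\ \varepsilon_j\ }\id\,]\quad\text{in degrees $0$ and $1$},\qquad \al_j=\varepsilon_j\iota_j .
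\]
Let $g'$ be $g$ with the entries $g_j,g_{j+1}$ exchanged. If $g_j=g_{j+1}$, then $\Theta_j\nabla(g)=0$. If $g_j>g_{j+1}$, then $\Theta_j\nabla(g)\cong\Theta_j\nabla(g')$, and there is a nonsplit exact sequence \cite[II.7.11--19]{Jan}
\begin{equation}\label{eq:ses}
0\to\nabla(g)\to\Theta_j\nabla(g)\to\nabla(g')\to0 .
\end{equation}
By adjunction, its maps are $\iota_j$ and $\varepsilon_j$ up to scalars. As it does not split, $\al_j$ acts as zero on every $\nabla(g)$. So in the derived category,
\begin{equation}\label{eq:T}
\T_j\nabla(g)\ \text{ is }\ \begin{cases}\nabla(g')&\text{if }g_j<g_{j+1},\\ \nabla(g)[-1]&\text{if }g_j=g_{j+1},\\ \text{an extension of $\nabla(g')$ by $\nabla(g)\oplus\nabla(g)[-1]$}&\text{if }g_j>g_{j+1}.\end{cases}
\end{equation}

Riche and Williamson \cite[Part~2]{RW} proved that for $p>n\ge3$ the wall-crossing functors and their adjunction maps define an action of the diagrammatic Hecke category on the principal block of $\GL_n$. Write $\al_j=y_j-y_{j+1}$, and let $\Sy_n$ permute the symbols $y_j$. We use the following standard relations in that category and its homotopy category, see \cite{Rou} and \cite[Ch.~8, 10, 19]{EMTW}.
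\begin{enumerate}
\item[(H1)] Polynomials in the $\al_j$ act on the identity functor. A polynomial fixed by $s_j$ acts in the same way before and after $\Theta_j$. For any polynomial $f$, the action of $f$ after $\T_j$ is homotopic to the action of $s_jf$ before $\T_j$.
\item[(H2)] $\Theta_j\Theta_j=\Theta_j\oplus\al_j\Theta_j$, where $\al_j$ acts between the two factors.
\item[(H3)] If $|j-l|>1$, then $\Theta_j$ and $\T_j$ commute with $\Theta_l$ and $\T_l$. If $|j-l|=1$, then $\T_j\T_l\Theta_j\simeq\Theta_l\T_j\T_l$.
\end{enumerate}
In the last relation, both sides reduce to the same two-term complex, whose second term is $\Theta_l\Theta_j$.

\section{Computational Complexity}

\subsection{From vanishing to a collapse}
Recall that $\CeqP$ is the class of zero sets of $\GapP$ functions. The next statement is the $\PSPACE$ version of the argument in \cite[\S3.1]{IPP}.

\begin{proposition}\label{p:collapse}
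Let $f$ be a nonnegative integer function such that $\{f\ne0\}$ is $\PSPACE$-hard under many-one reductions. If $f\in\sharpP$, then $\NP=\PSPACE$. If $f\in\GapP$, then $\CeqP=\PSPACE$.
\end{proposition}

\begin{proof}
In the first case $\{f\ne0\}\in\NP$. In the second case $\{f=0\}\in\CeqP$, and this language is also $\PSPACE$-hard because $\PSPACE$ is closed under complement. Both $\NP$ and $\CeqP$ are contained in $\PSPACE$ and closed under many-one reductions.
\end{proof}

\subsection{Flip machines}
A \emph{flip machine} has finitely many bits and finitely many states, one of which is the halting state. In any other state $q$, it reads the value $c$ of a specified bit $i(q)$, flips that bit, and passes to a specified state $q^c$. A \emph{configuration} is a state together with values of all the bits.

\medskip\noindent
Problem \textsc{Immortality}:
\begin{itemize}
\item Input: A flip machine.
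\item Question: Is there a configuration from which it never halts?
\end{itemize}

\begin{lemma}\label{l:immortal}
\textsc{Immortality} is $\PSPACE$-hard.
\end{lemma}

\begin{proof}
A bit can be tested or assigned with at most two flips. So a flip machine of polynomial size can simulate a polynomial space algorithm on a given input. We use a main loop that performs one step of the algorithm and increments a counter, long enough that the genuine computation never overflows it. On rejection the machine halts. On acceptance or overflow it clears the counter, writes the initial configuration, and starts again.

From any configuration, the machine either halts or eventually restarts. After a restart it runs forever if and only if the input is accepted.
\end{proof}

\subsection{Sliding tokens}
Let $(U,D)$ be a simple graph and let $\operatorname{char}\kk\ne2$. Put
\[
A(D)=\kk[z_u\mid u\in U]\,\big/\,\big(z_u^2\ \ (u\in U),\ \ z_az_b\ \ (ab\in D)\big).
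\]
The monomials $z^I$ of the independent sets $I$ form a basis. For an edge $ab\in D$, multiplication by $z_a+z_b$ is a well-defined map $A(D)\to A(D\setminus ab)$. Given a set $D_0\subseteq D$ of \emph{sliding edges}, define
\[
\cK(D,D_0)=\{f\in A(D)\mid (z_a+z_b)f=0\text{ in }A(D\setminus ab)\text{ for all }ab\in D_0\}.
\]

\begin{proposition}\label{p:slide}
Given a flip machine, one can compute $(U,D,D_0)$ in polynomial time such that, over every field of characteristic $\ne2$, we have $\cK(D,D_0)\ne0$ if and only if the machine has an infinite run.
\end{proposition}

\begin{proof}
The space $\cK(D,D_0)$ is an ideal of $A(D)$. So it is nonzero if and only if it meets the socle, which is spanned by the maximal independent sets. Say that two independent sets differ by a \emph{slide} if they are $J\setminus a$ and $J\setminus b$, where $a,b\in J$ and $ab\in D_0$. Comparing coefficients, the socle elements $\sum f(I)z^I$ of $\cK(D,D_0)$ are the functions $f$ on independent sets such that
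\begin{equation}\label{eq:slide}
f(I)=0\ \text{ if $I$ is not maximal},\qquad f(I)=-f(I')\ \text{ if $I,I'$ differ by a slide}.
\end{equation}

The vertex set is a disjoint union of cliques. Bit $i$ has the clique $\{0_i,\circ_i,1_i\}$. The \emph{control clique} contains all states, two extra vertices $e,e'$, and three vertices $u_{q,c},\,w_{q,c},\,u'_{q,c}$ for each nonhalting state $q$ and each $c\in\{0,1\}$. The remaining edges are as follows.
\begin{itemize}
\item Join $\circ_i$ to every control vertex, except the $w_{q,c}$ with $i(q)=i$.
\item Join $u_{q,c}$ to $(1-c)_{i(q)}$, and join $u'_{q,c}$ to $c_{i(q)}$.
\end{itemize}
The sliding edges are those of the paths $(0_i,\circ_i,1_i)$ and $(q,u_{q,c},w_{q,c},u'_{q,c},q^c)$, and those of the triangle formed by $e$, $e'$ and the halting state.

Let $f$ satisfy \eqref{eq:slide}. If $I$ has no control vertex, slide each $\circ_i\in I$ to $0_i$. The halting state can be added to the resulting set, so $f(I)=0$. If $I$ is maximal and has a control vertex, then it meets every clique, because no control vertex is joined to both $0_i$ and $1_i$. Conversely, independent sets that meet every clique are maximal, and slides preserve this property.

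These sets include the configurations of the machine. Each step of the machine becomes a path of six slides, where we display the control vertex and the value of bit $i(q)$:
\[
(q,c),\ (u_{q,c},c),\ (w_{q,c},c),\ (w_{q,c},\circ),\ (w_{q,c},1-c),\ (u'_{q,c},1-c),\ (q^c,1-c).
\]
Each halting configuration lies on a triangle of slides. There are no other such sets and no other slides between them. Since six is even and three is odd, solutions of \eqref{eq:slide} correspond to functions on configurations that are constant along steps and vanish on halting configurations. The indicator function of the configurations that never halt is one of these, and every such function vanishes on all other configurations.
\end{proof}

\section{Main result}

We first express a homomorphism space as a space of joint eigenvectors (\S\ref{ss:eigen}). We then show that these eigenvector problems simulate arbitrary sequences of the functors $\Theta_j$ and $\T_j$ (\S\ref{ss:simulate}). Finally we find a sequence that produces $\cK(D,D_0)$ (\S\S\ref{ss:program}--\ref{ss:value}).

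\subsection{Homomorphisms and eigenvectors}\label{ss:eigen}
For $J=(j_1,\dots,j_d)$, let $v_J\in V^{\otimes d}$ be the basis tensor with $v_{j_k}$ in copy $k$, and define $v_J^*\in(V^*)^{\otimes d}$ likewise. We define $\Omega_k$ on $(V^*)^{\otimes d}\otimes Y$ by the same formula as before.

\begin{lemma}\label{l:ev}
Let $\dim V=N$, and let $M$ be $V^{\otimes d}$ or $(V^*)^{\otimes d}$. In either setting, projection to the highest weight line of $\nabla(\mu)$ gives an $\Sy_d$-equivariant injection $\ev:\Sing_\la(M\otimes\nabla(\mu))\to M_{\la-\mu}$. Under it, $\Omega_k$ becomes the restriction of the operator given, respectively, by
\[
\Omega_kv_J=\beta_{j_k}v_J-\sum_{l:\,j_l>j_k}(k\,l)v_J,\qquad
-\Omega_kv^*_J=(\beta_{j_k}+N-1)v^*_J+\sum_{l:\,j_l<j_k}(k\,l)v^*_J .
\]
\end{lemma}

\begin{proof}
Expand a nonzero highest weight vector $w$ in a weight basis of $M$. A coefficient of maximal weight is a highest weight vector of $\nabla(\mu)$, so it has weight $\mu$. This proves injectivity.

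Let $E^\nabla_{ba}$ denote the action on $\nabla(\mu)$. If $b>a$, then $\ev\,E^\nabla_{ba}w=0$. If $b=a$, it equals $\mu_a\,\ev\,w$. If $b<a$, then $E^\nabla_{ba}w=-E^M_{ba}w$. So $\Omega_k$ becomes $\sum_a\mu_aE^{(k)}_{aa}-\sum_{b<a}E^{(k)}_{ab}E^M_{ba}$, and evaluating on basis tensors gives the two formulas.
\end{proof}

An \emph{eigenvector problem} consists of the following data:
\begin{itemize}
\item a weakly increasing word $h\in\ZZ^n$ in which no label occurs more than twice;
\item an integer $t\ge1$, and a sequence $i_1,\dots,i_d\in\{1,\dots,n+t-1\}$, where $d=nt$;
\item a set $\Pi\subseteq\{1,\dots,d-1\}$ with no two consecutive elements, such that $i_{k+1}=i_k+1$ for $k\in\Pi$.
\end{itemize}
Associate row $r$ with position $n+1-r$ of $h$. Let $\cN\subseteq(\kk^n)^{\otimes d}$ consist of the vectors of weight $(t,\dots,t)$ that are killed by $E_{r,r+1}$ whenever rows $r$ and $r+1$ have equal labels. Define $\Omega_k$ by the first formula of Lemma~\ref{l:ev} with $\beta_r=n+1-r$, define $x_k$ from it as in \S\ref{ss:boxes}, and put
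\[
\cE(\kk)=\{m\in\cN\mid x_km=i_km\text{ for all }k,\ \ s_km=m\text{ for }k\in\Pi\}.
\]
This is the kernel of an integer matrix that does not depend on $\kk$.

Assume that the characteristic is $0$ or exceeds $10d$. Let $\la$ be obtained from $\mu$ by moving $n$ beads up by $t$. Suppose that these beads, in order, are equal in $\kk$ to $n,n-1,\dots,1$, and that $\la/\mu$ consists of one rectangle for each label of $h$, with as many rows as that label has occurrences. Suppose also that different rectangles share no column, or in characteristic $0$ lie in different blocks. Then
\begin{equation}\label{eq:N}
\ev:\ \Sing_\la\big(V^{\otimes d}\otimes\nabla(\mu)\big)\ \xrightarrow{\ \sim\ }\ \cN,
\end{equation}
compatibly with all $x_k$ and $s_k$. Indeed, if rows $r,r+1$ belong to one rectangle, then $\nabla(\mu)$ has no weight vector one step below $\mu$ along that simple root, so $E_{r,r+1}$ kills the image. By Pieri's rule and $\mathfrak{sl}_2$-theory, the dimension of each side is the number of standard tableaux of shape $\la/\mu$.

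\begin{proposition}\label{p:hom}
Given an eigenvector problem, one can compute the following in polynomial time.
\begin{enumerate}
\item A parabolic $P$ and weights $\la,\mu$ with $M_P(\mu)$ scalar and $\Hom(M_P(\la),M_P(\mu))\cong\cE(\CC)$.
\item For a given prime $p>10d$, partitions $\la,\mu$ with $\Hom(\Delta(\la),\Delta(\mu))\cong\cE(\kk)$ in characteristic~$p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut $i_1,\dots,i_d$ into \emph{segments}: the pairs $(i_k,i_{k+1})$ with $k\in\Pi$, and the remaining single terms. We describe $\mu$ and $\la$ block by block, each block being a set of \emph{sites}.
\begin{itemize}
\item First comes an \emph{upper block} for each segment, in order. If the segment runs from $a$ to $e$, the block of $\mu$ has sites $e+1,\dots,n+t$. In $\la$, the site $e+1$ is moved down to $a$.
\item Then comes a \emph{lower block} for each label of $h$, in decreasing order. If the last position of that label is $j$, the block of $\mu$ has sites $0,\dots,j$. In $\la$, the one or two sites that are positions of the label are moved up by $t$.
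\end{itemize}
In characteristic $0$, these are the blocks of $P$ and the beads are the sites, so $M_P(\mu)$ is scalar. In characteristic $p$, subtract $bp$ from the sites of the $b$-th block to obtain the beads. A twist by the determinant, which we ignore, then turns $\la$ and $\mu$ into partitions.

Write the natural module as $W\oplus V$, according to upper and lower blocks. Split the weights as $\mu=(\mu^1,\mu^2)$ and $\la=(\la^1,\la^2)$, and put $X=\Delta(\mu^1)$, $Y=\Delta(\mu^2)$ and $N=\dim W$.

\smallskip\emph{Step 1: parabolic induction.}
Grade $\Delta(\mu)$ by the number of boxes moved from $W$ to $V$. Its part of degree $\ell\le d$ is $\mathrm{Sym}^\ell(W^*\otimes V)\otimes X\otimes Y$, where $w_i^*\otimes v_j$ stands for the lowering operator $E_{ji}$. In characteristic $0$, this is transitivity of induction. In characteristic $p$, the module $\Delta(\mu)$ is a quotient of the induced module. By Weyl's formula their characters agree in these degrees, because the last part of $\mu^1$ exceeds the first part of $\mu^2$ by more than $d$.

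Since $d!$ is invertible, the vectors of weight $\la$ that are highest weight vectors for the Levi factor form the space
\[
(\cN_W\otimes\cN_V)^{\Sy_d},\qquad \cN_W=\Sing_{\la^1}\big((W^*)^{\otimes d}\otimes X\big),\quad \cN_V=\Sing_{\la^2}\big(V^{\otimes d}\otimes Y\big).
\]
Such a vector lies in $\Sing_\la\Delta(\mu)$ if and only if it is killed by all $E_{ab}$ with $a$ an index of $W$ and $b$ an index of $V$. Divided powers add no condition, because $d<p$.

\smallskip\emph{Step 2: replacing $\Delta$ by $\nabla$.}
The upper blocks of $\mu$ are nested sets of sites, and so are the lower blocks. A $0/1$ matrix with nested rows is the only $0/1$ matrix with its row and column sums. In characteristic $0$, the linkage principle therefore shows that $X$ and $Y$ are simple, and equal to $\nabla(\mu^1)$ and $\nabla(\mu^2)$.

In characteristic $p$, the space $\cN_W$ depends only on those weight spaces of $X$ whose partial sums are within $d$ of the partial sums of $\mu^1$. Suppose a composition factor with highest weight $\kappa$ has such a weight. Then each bead of $\kappa$ is within $d$ of the corresponding bead of $\mu^1$. All sites thus stay in an interval of length less than $p$, so residues determine sites, and the same argument gives $\kappa=\mu^1$. Hence $X\to\nabla(\mu^1)$ is an isomorphism on the weight spaces that matter. The same holds for $Y$.

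So Lemma~\ref{l:ev} applies in both settings. By \eqref{eq:N}, we have $\cN_V\cong\cN$. Here $x_k$ corresponds to $x_k+N$, because restricting to the rows of $V$ raises all beads by $N$. By Pieri's rule, $\cN_W$ is the entire weight space of $(W^*)^{\otimes d}$ of weight $\la^1-\mu^1$. Its basis is the $\Sy_d$-orbit of one tensor $v^*_J$ with $J$ weakly increasing, and the stabilizer of $J$ is generated by the $s_k$ with $k\in\Pi$. Taking the coefficient of $v_J^*$ thus identifies
\[
(\cN_W\otimes\cN_V)^{\Sy_d}\cong\{m\in\cN_V\mid s_km=m\text{ for }k\in\Pi\}.
\]

\smallskip\emph{Step 3: the remaining raising operators.}
For indices $a,i,i'$ of $W$ and $b,j,j'$ of $V$, we have
\[
[E_{ab},E_{ji}]=\delta_{bj}E_{ai}-\delta_{ai}E_{jb},\qquad
[[E_{ab},E_{ji}],E_{j'i'}]=-\delta_{bj}\delta_{ai'}E_{j'i}-\delta_{ai}\delta_{bj'}E_{ji'} .
\]
Let $w$ be $\Sy_d$-invariant. A transposition has the same effect on $w$ whether it acts on the copies of $W^*$ or on those of $V$. Using this and the two commutators, we find that $\sum_{a,b}(w_a^*\otimes v_b)\otimes E_{ab}w$ equals $d\cdot R_1w$, where
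\[
R_kw=\Big(-\Omega_k^W-\Omega^V_k-\sum_{l\ne k}(k\,l)^W\Big)w=\Big(-\Omega_k^W-\sum_{l>k}(k\,l)^W\Big)w-x_kw .
\]
The group $\Sy_d$ permutes the vectors $R_kw$. So $R_1w=0$ if and only if the coefficient of $v_J^*$ vanishes in every $R_kw$.

Let $m$ be the coefficient of $v^*_J$ in $w$, and let $k$ lie in the segment that ends at $e$. We apply the second formula of Lemma~\ref{l:ev}, in which $\beta_{j_k}=e+1$ in $\kk$. As $J$ is weakly increasing, the transpositions with $j_l>j_k$ cancel. The coefficient of $v_J^*$ in $R_kw$ is therefore
\[
\big(e+N-\#\{l>k\mid j_l=j_k\}\big)m-x_km=(i_k+N)m-x_km .
\]
Under $\cN_V\cong\cN$, the vanishing of these vectors is the condition $x_km=i_km$. Hence $\Sing_\la\Delta(\mu)\cong\cE(\kk)$.
\end{proof}

\subsection{Programs}\label{ss:simulate}
A \emph{program} is a finite sequence of instructions $\Theta_j$ or $\T_j$. Their composite $\mathsf P$ is a complex of exact functors in nonnegative degrees. Fix a weakly increasing word $h$ in which no label occurs more than twice. The \emph{value} of the program is
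\[
\Hom\big(\Delta(h),H^0(\mathsf P\,\nabla(h))\big).
\]

\begin{proposition}\label{p:sim}
Given $h$ and a program with $t$ instructions, one can compute an eigenvector problem in polynomial time with the following property. In every characteristic $p>10nt$, the value is nonzero if and only if $\cE(\kk)\ne0$.
\end{proposition}

\begin{proof}
We realize $\det\otimes\Theta_j$ and $\det\otimes\T_j$ by means of the $F_i$. All isomorphisms of functors below are on modules filtered by the $\nabla(g)$.

\smallskip\emph{Step 1: the functor $\sigma=F_1F_2\cdots F_n$ is isomorphic to $\det\otimes-$.}
View $\det\otimes Y$ as the antisymmetric part of $V^{\otimes n}\otimes Y$. By linkage, it lies in the sum of the generalized eigenspaces indexed by permutations of $(1,\dots,n)$. Let $m$ be antisymmetric. Let $m'$ be a component with entries $a>b$ in places $k,k+1$, and let $m''$ be the component with these entries exchanged. Then
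\[
\theta_km'=-\big(1+(x_{k+1}-x_k)^{-1}\big)m'' .
\]
The operator on the right is invertible, since $a-b\not\equiv-1\pmod p$. So if the component for $(n,\dots,1)$ vanishes, all components vanish. Thus the projection $\det\otimes Y\to\sigma Y$ is injective. It is bijective because $\sigma\nabla(g)\cong\det\otimes\nabla(g)$.

\smallskip\emph{Step 2: realizing $\Theta_j$.}
Write $\sigma=Q'\Sigma Q$, where $Q=F_{j+2}\cdots F_n$, $\Sigma=F_jF_{j+1}$ and $Q'=F_1\cdots F_{j-1}$. Each factor is an equivalence. The functor $Q$ commutes with $E_j$. Its inverse is a product of functors $E_l$ with $l\ne j$, so $Q$ also commutes with $F_j$. On the linkage class reached by $F_jQ$,
\[
\Sigma^{-1}F_{j+1}=E_{j+1}E_jF_{j+1}\cong E_{j+1}F_{j+1}E_j\cong E_j .
\]
Hence $Q'F_{j+1}F_jQ\cong\sigma\Theta_j$.

\smallskip\emph{Step 3: realizing $\T_j$.}
The map $\theta:F_{j+1}F_j\to F_jF_{j+1}$ now yields a natural transformation $\varphi:\Theta_j\to\id$. We claim that $\varphi$ is nonzero on $\nabla(g)$ when $g_j<g_{j+1}$.

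In $Q\nabla(g)$, let the beads of residues $j+1$ and $j$ lie in rows $r<r'$. Apply Lemma~\ref{l:ev} with $d=2$ to the weight obtained by adding a box to each of these rows. Both spaces are two-dimensional. The vector $w$ corresponding to $v_{(r',r)}$ satisfies $x_1w=jw$, so it spans the eigenspace for $(j,j+1)$. Since $s_1w$ is not a multiple of $w$, we get $\theta_1w\ne0$. This proves the claim.

By adjunction, $\varphi=\varepsilon_j\circ E_j\eta$ for an endomorphism $\eta$ of $F_j$. By the claim, $\eta$ is a nonzero scalar on $F_j\nabla(g)$ when $g_j<g_{j+1}$. For such $g$, the map $\iota_j$ sends $\nabla(g)$ into the submodule $\nabla(g')$ of $\Theta_j\nabla(g)$, and $F_j\iota_j$ is injective. So $F_j$ turns this map $\nabla(g)\to\nabla(g')$ into an isomorphism, and $\eta$ is a nonzero scalar on $F_j\nabla(g')$ as well. Thus $\eta$ is invertible, and the complex given by $\varphi$ is isomorphic to $\T_j$.

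\smallskip\emph{Step 4: the eigenvector problem.}
Replace an instruction with index $j$, preceded by $c$ instructions, by the sequence
\[
c+n,\ c+n-1,\ \dots,\ c+j+2,\quad c+j,\ c+j+1,\quad c+j-1,\ \dots,\ c+1 .
\]
The shift by $c$ accounts for the accumulated twist by $\det^c$. If the instruction is $\T_j$, put the place of the term $c+j$ into $\Pi$. Concatenating gives $i_1,\dots,i_d$.

Apply \eqref{eq:N} to the highest weights of $\nabla(h)$ and $\det^t\otimes\nabla(h)$. By Steps 1--3, the value of the program is the subspace of the generalized $(i_1,\dots,i_d)$-eigenspace of $\cN$ killed by all $\theta_k$ with $k\in\Pi$. This subspace is stable under the commuting operators $x_k$. So it is nonzero if and only if it contains a joint eigenvector. On a joint eigenvector, $\theta_k=s_k-1$ for $k\in\Pi$.
\end{proof}

\subsection{The program of a graph}\label{ss:program}
A \emph{history} of a program is a sequence of words, with one step for each instruction. At an instruction with index $j$, the following steps are allowed from a word $g$.
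\begin{itemize}
\item At $\Theta_j$, we may keep or exchange $g_j,g_{j+1}$ if they differ. If they are equal, there is no step.
\item At $\T_j$, we must exchange if $g_j<g_{j+1}$, and we may keep or exchange if $g_j>g_{j+1}$. If $g_j=g_{j+1}$, the word is kept, and we call this a \emph{collision}.
\end{itemize}

\begin{lemma}\label{l:hist}
If there is no history from $g$ to $h$, then the complex $\Hom(\Delta(h),\mathsf P\,\nabla(g))$ is acyclic. If there is exactly one, and it has no collision, then $H^0$ of this complex is one-dimensional.
\end{lemma}

\begin{proof}
Use induction on the length of the program, applying \eqref{eq:ses} or \eqref{eq:T} to the first instruction. Sections that admit no history to $h$ contribute acyclic complexes. The shifted copy $\nabla(g)[-1]$ in the last case of \eqref{eq:T} is a direct summand of its section and contributes only in positive degrees.
\end{proof}

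Think of a sequence of instructions $\T_j$ as a braid, whose \emph{strands} cross at each instruction. In a history, each strand carries a label. The labels stay on their strands when they are exchanged, and switch strands when their order is kept. Therefore:
\begin{equation}\label{eq:mono}
\begin{gathered}
\text{on a strand moving right the label never increases,}\\
\text{and on a strand moving left it never decreases.}
\end{gathered}
\end{equation}

Let $(U,D)$ be a graph with $w\ge2$ vertices. The labels will come in \emph{generations} of $2w$ labels each, all smaller than those of earlier generations. Within a generation at most one label is repeated, and it occurs twice. Let $h$ list the labels of all generations in weakly increasing order.

Between operations, the word consists of a \emph{waiting zone} on the left, an \emph{active zone} of length $2w$, and a \emph{finished zone} on the right. Finished positions are never touched again. The active zone is divided into $w$ pairs of adjacent positions, called \emph{registers}, one for each vertex. Each register is assigned two labels $a^-<a^+$ of the current generation. It is \emph{empty} if it reads $(a^-,a^+)$, and \emph{full} if it reads $(a^+,a^-)$. Initially the active zone is at the right end of $h$, and all registers are empty. We use three operations.

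\smallskip\noindent\textbf{Refresh.} Assign two labels $b^-<b^+$ of the next generation to each register, in any desired way. Then perform three stages, using only instructions $\T_j$.
\begin{enumerate}
\item Move the rightmost $2w$ waiting strands to the right, one at a time and largest label first, so that each register is directly followed by its $b^-,b^+$. Of two equal labels, the first to move goes further. Each register now begins a group of four positions.
\item In each group, move the strand of $b^-$ two places to the left, and then do the same with the strand of $b^+$. The register now occupies the last two positions. The first two strands of the group are \emph{meant} to carry $a^-$ and $a^+$, in this order.
\item Move the first two strands of all groups to the right end of the active zone, where they become finished. Do this one strand at a time, in decreasing order of the labels they are meant to carry. In a tie, take the right strand first.
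\end{enumerate}

\noindent\textbf{Swap.} Suppose both labels of a register are smaller than both labels of the next register on its right. Cross the two registers, using four instructions $\T_j$.

\smallskip\noindent\textbf{Test.} Suppose the lower label of a register equals the upper label of the next register on its right. Apply $\Theta_j$ to the two middle positions.

\begin{lemma}\label{l:refresh}
Consider a word that agrees with $h$ in the waiting and finished zones. There is a history through a Refresh that agrees with $h$ on the newly finished positions if and only if every register holds its assigned labels. This history is then unique and has no collision. After it, every register holds its new labels, and it is full if and only if it was full before.
\end{lemma}

\begin{proof}
In stage 1, each moving label is smaller than all labels it passes, so all steps are forced exchanges.

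In stage 3, each moving strand has to arrive with the largest label that is still active. By \eqref{eq:mono}, it carries that label all the way, and the other strands keep theirs. So after stage 2 every group must begin with $a^-,a^+$. Stage 2 preserves the set of labels in a group, so the register must have held $a^-$ and $a^+$. In that case the tie rule prevents collisions in stage 3.

In stage 2 we have $b^-<b^+<a^-<a^+$. The first moving strand starts with $b^-$ and must end with $a^-$. By \eqref{eq:mono}, it cannot take $a^+$. So the history exchanges at $a^+$ and keeps the order at $a^-$, which replaces $a^-$ by $b^-$ in the register. The second strand starts with $b^+$ and must end with $a^+$. It is forced to exchange with $b^-$, and it must keep the order at $a^+$, which replaces $a^+$ by $b^+$.
\end{proof}

We now assemble the program. It begins with $\Theta_U$, the product of the $\Theta_j$ acting on the $w$ registers, followed by a Refresh. Then, for each edge of $D$, it brings the two registers together by Swaps and performs a Test. Every Swap and every Test is followed by a Refresh. Each Refresh chooses the new generation to suit the next operation. The first and last generations have distinct labels, assigned to the registers in increasing order. The program ends with $\Theta'_U$, the product of the $\Theta_j$ acting on the registers in their final positions.

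For $D'\subseteq D$, let $\mathsf P_{D'}$ be the part of this program after $\Theta_U$, with the Test instructions for edges outside $D'$ omitted. Define the left exact functor
\[
\Psi_{D'}(Y)=\Hom\big(\Delta(h),H^0(\mathsf P_{D'}Y)\big).
\]
The maps $\iota_j$ at the Tests give a natural transformation $\pi_{D'}:\Psi_\varnothing\to\Psi_{D'}$. For $I\subseteq U$, let $h_I$ be obtained from $h$ by making the registers in $I$ full.

\begin{lemma}\label{l:words}
If $I$ is independent in $(U,D')$, then $\Psi_{D'}(\nabla(h_I))$ is one-dimensional and $\pi_{D'}$ is an isomorphism on $\nabla(h_I)$. Otherwise $\Psi_{D'}(\nabla(h_I))=0$.
\end{lemma}

\begin{proof}
We follow the histories from $h_I$ to $h$. By Lemma~\ref{l:refresh}, a Refresh preserves the set of full registers. A Swap consists of four forced exchanges, so it does too.

At a Test, the two middle labels are equal exactly when both registers are full, and then the history stops. Otherwise the left one is larger. Exchanging them gives the registers wrong labels, so that history does not survive the next Refresh. Hence the order must be kept. Finally, $\Theta'_U$ can restore the increasing order in exactly one way.

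So there is no history if $I$ contains an edge of $D'$. Otherwise there is exactly one, it has no collision, and it is the same for all such $D'$. Lemma~\ref{l:hist} gives the dimensions. At each Test along this history, $\iota_j$ is the inclusion in \eqref{eq:ses}, and its cokernel admits no history to $h$. The induction in Lemma~\ref{l:hist} therefore shows that $\pi_{D'}$ is an isomorphism.
\end{proof}

\subsection{The value of the program}\label{ss:value}
Put $Y=\Theta_U\nabla(h)$. It has a filtration in which each $\nabla(h_I)$ occurs once. Let $\al_u$ be the root $\al_j$ of the register of $u$ in its initial position, and let $z_u$ act on $Y$ as $\al_u$. By (H1), a homogeneous polynomial of positive degree that is fixed by the reflections of all registers acts on $Y$ through $\nabla(h)$, and so acts as zero. In particular $z_u^2=0$. Thus $Y$ and all $\Psi_{D'}(Y)$ are modules over $A(\varnothing)$.

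\begin{proposition}\label{p:value}
There are isomorphisms $\Psi_{D'}(Y)\cong A(D')$, for all $D'\subseteq D$, with the following property. For $ab\in D$, the map $\Psi_D(Y)\to\Psi_{D\setminus ab}(Y)$ induced by $\varepsilon_j$ at the Test of $ab$ is multiplication by $-\frac12(z_a+z_b)$.
\end{proposition}

\begin{proof}
\emph{Step 1: no Tests.}
We have $\mathsf P_\varnothing=\Theta'_U\mathsf B$, where $\mathsf B$ is a braid in the $\T_j$. The two strands of each register run parallel through $\mathsf B$, and every other strand crosses both of them or neither. So (H3) gives $\mathsf B\Theta_U\simeq\Theta'_U\mathsf B$, and
\[
\Psi_\varnothing(Y)\cong\Hom\big(\Delta(h),\ \Theta_U'\Theta'_U\,H^0(\mathsf B\nabla(h))\big).
\]
By (H1), the operator $z_u$ acts here as the root of the register of $u$, placed between the two factors $\Theta'_U$. By (H2), the space is therefore $\bigoplus_{I\subseteq U}z^I\,\Psi_\varnothing(\nabla(h))$, with each summand isomorphic to $\Psi_\varnothing(\nabla(h))$. This last space is one-dimensional by Lemma~\ref{l:words}. Hence $\Psi_\varnothing(Y)\cong A(\varnothing)$.

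\smallskip\emph{Step 2: adding Tests.}
We have $\dim\Psi_\varnothing(Y)=2^w$, which is the sum of the dimensions of the $\Psi_\varnothing(\nabla(h_I))$. So the left exact functor $\Psi_\varnothing$ is exact along the filtration of $Y$. By Lemma~\ref{l:words}, the map $\pi_{D'}$ is surjective on every section. Induction along the filtration shows that $\pi_{D'}$ is surjective on $Y$, and that $\dim\Psi_{D'}(Y)$ is the number of independent sets of $(U,D')$.

Since roots act as zero on every $\nabla(g)$, the operator $z_u$ maps each extension \eqref{eq:ses} for the register of $u$ into its submodule, in which that register is full. Hence $z_az_b$ maps $Y$ into a submodule filtered by the $\nabla(h_I)$ with $a,b\in I$. If $ab\in D'$, then $\Psi_{D'}$ kills that submodule, by Lemma~\ref{l:words}. So $\pi_{D'}$ factors through $A(D')$. Comparing dimensions gives $\Psi_{D'}(Y)\cong A(D')$.

\smallskip\emph{Step 3: the maps $\varepsilon_j$.}
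Consider the Test of $ab$, with the register of $a$ on the left. Since $\varepsilon_j\iota_j=\al_j$, we have
\[
\varepsilon_j\circ\pi_D=\pi_{D\setminus ab}\circ\al_j ,
\]
where $\al_j$ acts on $\Psi_\varnothing(Y)$ at the time of this Test. Use (H1) to move $\al_j$ back along the strands to $Y$. Let the registers of $a$ and $b$ initially occupy positions $k,k+1$ and $l,l+1$. Then $\al_j$ becomes
\[
y_{k+1}-y_l=-\tfrac12(\al_a+\al_b)+\tfrac12(y_k+y_{k+1}-y_l-y_{l+1}).
\]
The last term is fixed by the reflections of all registers, so it acts as zero on $Y$.
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorems~\ref{thm:specht} and~\ref{thm:verma}]
Start with a flip machine, and let $(U,D,D_0)$ be given by Proposition~\ref{p:slide}. Take the program of \S\ref{ss:program}, and replace $\Theta_j$ by $\T_j$ in the Tests of the edges in $D_0$. It has polynomial size. Since $H^0\T_j=\ker\varepsilon_j$ and all functors involved are left exact, its value is
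\[
\bigcap_{ab\in D_0}\ker\big(\Psi_D(Y)\to\Psi_{D\setminus ab}(Y)\big).
\]
By Proposition~\ref{p:value}, this is $\cK(D,D_0)$. Proposition~\ref{p:sim} now gives an eigenvector problem such that, in every characteristic $p>10d$,
\[
\text{the machine has an infinite run}\iff\cK(D,D_0)\ne0\iff\cE(\kk)\ne0 .
\]

Choose a prime $p$ with $10d<p\le20d$. Proposition~\ref{p:hom}(2) and \eqref{eq:CL} give partitions of polynomial size with $\Hom(S^\mu,S^\la)\cong\cE(\kk)$. The dimension is unchanged on passing from $\kk$ to $\mathbb F_p$. With Lemma~\ref{l:immortal}, this proves hardness in Theorem~\ref{thm:specht}.

An integer matrix has the same rank over $\CC$ as modulo all but finitely many primes. So the machine has an infinite run if and only if $\cE(\CC)\ne0$. Proposition~\ref{p:hom}(1) now proves hardness in Theorem~\ref{thm:verma}.

For membership in $\PSPACE$, realize Specht modules as spans of polytabloids. Realize the relevant weight spaces of $M_P(\mu)$ as quotients of weight spaces of a Verma module, with their PBW bases. In both cases the homomorphism space is obtained by a bounded number of linear algebra operations on matrices of exponential size, whose entries are computable in polynomial space. These operations take polylogarithmic parallel time in the size of the matrices \cite{Mul}, and hence polylogarithmic space \cite{Bor}. This is polynomial in the length of the input.
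\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{p:collapse} to Theorems~\ref{thm:specht} and~\ref{thm:verma}.
\end{proof}

\section{Additional Remarks}

\subsection{Fixed characteristic}\label{ss:fixed}
Our reduction works for every prime $p>10d$, and its answer does not depend on which prime is chosen. It does not work for a fixed prime. Both the invertibility of $d!$ and Step~2 of Proposition~\ref{p:hom} require $p$ to grow with the instance. We expect Theorem~\ref{thm:specht} to hold for each fixed $p$, but we leave this open.

\subsection{Weyl modules and differential operators}
By Proposition~\ref{p:hom}(2), the same hardness holds for homomorphisms between Weyl modules of $\GL_N$. Homomorphisms of generalized Verma modules correspond to invariant differential operators between homogeneous vector bundles on partial flag manifolds. In this language, Theorem~\ref{thm:verma} says that the existence of such an operator is $\PSPACE$-complete, even when its source is a line bundle.

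\subsection{Affine Hecke algebras}
By Frobenius reciprocity, $\cE(\CC)$ is the space of homomorphisms to $\cN$ from a module of the degenerate affine Hecke algebra that is induced from characters, one for each segment. So existence of intertwining operators is $\PSPACE$-hard for these algebras as well, already when all segments of the source have length at most two.

\end{document}
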